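\documentclass[11pt, reqno]{amsart}

\usepackage[top=3.75cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}

\newcommand{\rH}{\mathrm{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
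\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\wtilde}{\widetilde}

\begin{document}

\title{Weil classes on nonsplit abelian sixfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a positive proportion of imaginary quadratic fields, we prove that the Weil classes are algebraic along a dense union of Hodge generic curves in a moduli space of abelian sixfolds of Weil type with nonsplit discriminant. The Hodge conjecture follows for all powers of the very general member of each curve. The cycles come from divisors on a surface whose second cohomology contains a half-spin representation of $\Spin(12)$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

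Let $K = \bQ(\sqrt{-d})$ be an imaginary quadratic field. A polarized abelian sixfold $A$ of Weil type for $K$ carries a plane of Hodge classes
\[
\textstyle \bigwedge^6_K \rH^1(A,\bQ) \subset \rH^6(A,\bQ),
\]
the Weil classes \cite{weil}. Such sixfolds vary in $9$-dimensional moduli spaces, indexed up to isogeny by a discriminant $\delta \in \bQ_{>0}/\Nm(K^\times)$. We normalize $\delta$ so that the \emph{split} case is $\delta = 1$. Markman \cite{markman} proved that the Weil classes are algebraic in the split case, and deduced the Hodge conjecture for abelian fourfolds. His proof deforms a semiregular sheaf, a step that Perry \cite{perry} has placed in a general framework with a view to further cases of the Hodge conjecture.

The next case is that of nonsplit sixfolds. This paper constructs Weil cycles on nonsplit sixfolds for infinitely many $K$. The sixfolds we treat are \emph{Hodge generic}, meaning that their Hodge group is the whole special unitary group. In particular they are simple, their endomorphism algebra is $K$, and their Weil classes are not polynomials in divisor classes. A subvariety of a moduli space is called Hodge generic if it contains a Hodge generic point.

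Suppose that neither $2$ nor $3$ splits in $K$. Then $K$ embeds in the quaternion algebra over $\bQ$ ramified exactly at $2$ and $3$, so this algebra equals $(-d,\delta_K)$ for a unique class $\delta_K \in \bQ_{>0}/\Nm(K^\times)$. Note that $\delta_K \neq 1$.

\begin{theorem}
\label{theorem-main}
Let $K$ be an imaginary quadratic field in which neither $2$ nor $3$ splits. Let $\mathcal{M}$ be a connected moduli space of polarized abelian sixfolds of Weil type for $K$, of discriminant~$\delta_K$. There is a countable collection of Hodge generic irreducible algebraic curves in $\mathcal{M}$, whose union is dense for the analytic topology, such that for each curve $Y$ in the collection:
\begin{enumerate}
\item The Weil classes of $A_y$ are algebraic for every $y \in Y$.
\item For all but countably many $y \in Y$, the sixfold $A_y$ is Hodge generic and the Hodge conjecture holds for every power of $A_y$.
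\end{enumerate}
\end{theorem}

The hypothesis holds for $d = 1, 3, 6, 10, 13, 19, 21, 22, \dots$, which account for $5/12$ of the imaginary quadratic fields ordered by discriminant. Theorem~\ref{theorem-main} falls short of settling the nonsplit case: it does not reach the very general point of $\mathcal{M}$, and it treats one nonsplit discriminant for each field. To our knowledge, however, no Hodge generic nonsplit sixfold with $K \neq \bQ(\sqrt{-1}), \bQ(\sqrt{-3})$ was previously known to satisfy the Hodge conjecture.

The proof rests on the fact that the Weil classes have square roots in a Hodge structure of weight $2$. The group $\SL_6 \subset \Spin(12)$ fixes a plane in one of the two half-spin representations, and this plane is spanned by two pure spinors whose squares are the Weil classes. For a sixfold of Weil type, that half-spin representation has Hodge numbers $(6,20,6)$. If it can be found in the cohomology of a surface, in such a way that Clifford multiplication is algebraic, then the Lefschetz $(1,1)$ theorem produces the Weil classes.

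We construct such a surface over a $7$-dimensional family of abelian twelvefolds with definite quaternionic multiplication. It is a cover of a theta divisor on a Prym threefold, and Clifford multiplication comes from a square root of the theta function. The moduli space of these twelvefolds has dimension $15$. For each $K$ as in the theorem, it contains $9$-dimensional subvarieties parameterizing squares of sixfolds of discriminant $\delta_K$. Their intersections with our family give the curves in Theorem~\ref{theorem-main}.

\subsection{Relation to earlier work}
The use of the plane of spinors is due to Markman \cite{markman}. In his argument it lies in the even cohomology of an abelian threefold, and a vector in it is the Chern character of a sheaf. Semiregularity, for instance in the form of \cite[Theorem~1.2]{perry}, then propagates the resulting cycle. That construction always yields split sixfolds. Here the same plane appears for a different rational form of $\Spin(12)$, and since it consists of divisor classes, no deformation argument is needed.

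Schoen \cite{schoen, schoen-addendum} and Koike \cite{koike} obtained Weil classes from cyclic covers of curves. Among imaginary quadratic fields this applies to $\bQ(\sqrt{-3})$ and $\bQ(\sqrt{-1})$. Quaternionic Prym varieties and their Hodge classes were studied by van Geemen and Verra \cite{vGV}. The idea of realizing Clifford multiplication through a dominant map from a product appears in Paranjape's work on K3 surfaces \cite{paranjape}, and our square root of the theta function was suggested by Lysenko's metaplectic theta sheaf \cite{lysenko}.

The preprint \cite{openai-CM} proves the Hodge conjecture for abelian varieties with complex multiplication, but these are never Hodge generic. Algebraicity of the Weil classes on all sixfolds would follow from the same statement for split eightfolds. A proof of the latter was announced in \cite{openai-eightfolds} and then withdrawn. We use neither preprint.

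\subsection{Organization of the paper}
The linear algebra relating Weil sixfolds to quaternionic twelvefolds is in \S\ref{section-weil}. In \S\ref{section-prym} we define the $7$-dimensional family and compute its invariants. The surface is constructed in \S\ref{section-theta}, and used in \S\ref{section-spinors} to produce Weil cycles. Theorem~\ref{theorem-main} is proved in~\S\ref{section-proof}.

\subsection{Conventions}
All varieties are over $\bC$. A complex cohomology class is \emph{algebraic} if it is a $\bC$-linear combination of cycle classes; for rational classes this is the usual notion. A tensor in the cohomology of several smooth projective varieties is algebraic if the corresponding class on their product is. Contractions of algebraic tensors are algebraic.

The \emph{Hodge group} is the special Mumford--Tate group. Its Lie algebra is the smallest algebraic Lie algebra over $\bQ$ whose complexification contains the operator $\Xi$ acting as $p-q$ on the $(p,q)$-part. Tate twists are omitted.

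\section{Weil sixfolds and quaternionic twelvefolds}
\label{section-weil}

\subsection{Sixfolds of Weil type}
We refer to \cite{vG} for the following facts. Let $A$ be a polarized abelian sixfold with an embedding $K \subset \End(A) \otimes \bQ$, such that the Rosati involution induces complex conjugation on $K$. The polarization of $H = \rH^1(A,\bQ)$ has the form $\Tr_{K/\bQ}(\sqrt{-d}\,h)$ for a $K$-hermitian form $h$. The sixfold is of \emph{Weil type} if $h$ has signature $(3,3)$, and then its discriminant is the class of $-\det h$. The discriminant determines $(H,h)$ up to isometry.

Write $H_{\bC} = H_+ \oplus H_-$ for the eigenspace decomposition under $K$. Each summand has Hodge numbers $(3,3)$, and the Weil classes span $\bigwedge^6 H_+ \oplus \bigwedge^6 H_-$. The Hodge group lies in $\SU(H)$, whose complexification is $\SL(H_+)$. The Hodge structures on $H$ compatible with $K$ and the polarization form a symmetric domain $\cD_H$ of dimension $9$. The connected moduli spaces with a given field and discriminant are quotients of $\cD_H$ by arithmetic groups.

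\begin{lemma}
\label{lemma-powers}
If $A$ is Hodge generic and its Weil classes are algebraic, then the Hodge conjecture holds for every power of $A$.
\end{lemma}

\begin{proof}
The cohomology of $A^n$ is a quotient of a sum of tensor powers of $H$, through algebraic maps. It therefore suffices to treat the $\SL(H_+)$-invariants in these tensor powers. By the first fundamental theorem of invariant theory, they are generated by the invariants in $H_{\bC} \otimes H_{\bC}$ and the two determinants in $H_{\bC}^{\otimes 6}$. The former are divisor classes on $A^2$. The latter are K\"unneth components of pullbacks of Weil classes along the sum map $A^6 \to A$, and these K\"unneth projectors are algebraic.
\end{proof}

\subsection{Quaternionic forms}
Let $\omega$ be a primitive cube root of unity, and let
\[
B = \bQ(\omega) \oplus \bQ(\omega) j, \qquad j^2 = -1, \quad j\omega j^{-1} = \omega^{-1}.
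\]
This is the quaternion algebra ramified at $3$ and $\infty$. Let $V$ be a $B$-module of rank $6$ with a nondegenerate skew-hermitian form. The reduced trace of the form is symplectic. The identity component $\SO(V)$ of the isometry group is a $\bQ$-form of $\SO_{12}$ with real points $\SO^*(12)$. The polarized $B$-linear Hodge structures of type $(1,0)+(0,1)$ on $V$ form a symmetric domain $\cD_V$ of dimension $15$.

Suppose that $K$ embeds in $B$, with $\sqrt{-d} \mapsto k$. A hermitian space $H = \langle a_1, \dots, a_6 \rangle$ over $K$ gives the skew-hermitian space $V = H \otimes_K B = \langle a_1 k, \dots, a_6 k \rangle$. When $H$ has signature $(3,3)$, this realizes $\cD_H$ as a Mumford--Tate subdomain of $\cD_V$, along which $V \cong H^{\oplus 2}$ as a Hodge structure.

\begin{lemma}
\label{lemma-embedding}
Let $V$ be the orthogonal sum of a nonzero rational multiple of $\langle j,j \rangle$ and a hyperbolic space of rank $4$. If neither $2$ nor $3$ splits in $K$, then $K$ embeds in $B$ and $V \cong H \otimes_K B$, where $H$ has signature $(3,3)$ and discriminant $\delta_K$.
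\end{lemma}

\begin{proof}
The field $K$ embeds in $B$ because $3$ does not split in it.

Let $x \in B$ be a nonzero pure quaternion and let $c \in \bQ^\times$. We claim that the similarity class of $\langle x, -cx \rangle$ depends only on the isomorphism class of the quaternion algebra $(x^2,c)$. The endomorphism algebra of this space is $B \otimes \mathrm{M}_2(\bQ)$, with an adjoint involution of orthogonal type. The elements
\[
x \otimes \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}
\quad \text{and} \quad
1 \otimes \begin{pmatrix} 0 & c \\ 1 & 0 \end{pmatrix}
\]
are skew for the involution, anticommute, and have squares $x^2$ and $c$. So they generate a copy of $(x^2,c)$ on which the involution is the canonical one. Its centralizer is a quaternion algebra Brauer equivalent to $B \otimes (x^2,c)$. On the centralizer the involution must be symplectic, hence again canonical. Thus $(x^2,c)$ determines the algebra with involution, which determines the form up to similarity \cite[\S4.A]{KMRT}. This proves the claim.

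Multiplying a basis vector by $\sqrt{-3} \in B$ shows that $\langle j \rangle \cong \langle -3j \rangle$, so $\langle j,j \rangle \cong \langle j,-3j \rangle$. The algebra $(-1,3)$ is ramified exactly at $2$ and $3$, and so is isomorphic to $(-d,\delta_K)$. By the claim, $\langle j,j \rangle$ is similar to $\langle k,-\delta_K k \rangle$. We may therefore take
\[
H = \langle a, -a\delta_K, 1, -1, 1, -1 \rangle
\]
for a suitable $a \in \bQ^\times$.
\end{proof}

\section{A family of quaternionic Prym varieties}
\label{section-prym}

Let $Q \subset B^\times$ be the group of order $12$ generated by $\omega$ and $j$. It contains the group $\mu_6 = \langle \omega, -1 \rangle$ with index $2$, and $B$ is a simple factor of $\bQ[Q]$.

\begin{construction}
\label{construction-family}
Let $\Sigma$ be an oriented surface of genus $2$ with four punctures. Present $\pi_1(\Sigma)$ by standard generators with the relation $[a_1,b_1][a_2,b_2]c_1c_2c_3c_4 = 1$. Define a surjection $\rho \colon \pi_1(\Sigma) \to Q$ by
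\[
\rho(a_1) = \rho(b_1) = \rho(b_2) = 1, \qquad \rho(a_2) = \omega, \qquad \rho(c_i) = j \quad (1 \leq i \leq 4).
\]
Let $T$ be a smooth connected quasi-projective variety, \'etale over $\mathcal{M}_{2,4}$, which carries a family of $Q$-covers $\wtilde{C} \to C$ of topological type $\rho$. Thus $\dim T = 7$. We may freely replace $T$ by a connected quasi-projective variety \'etale over it.

For a cover in this family, let $V \subset \rH^1(\wtilde{C},\bQ)$ be the summand on which $\bQ[Q]$ acts through~$B$. The cup product on $V$ is the reduced trace of a skew-hermitian form.

The curve $C' = \wtilde{C}/\mu_6$ has genus $5$. The double cover $\pi \colon C' \to C$ has an involution $\sigma$ and a ramification divisor $R$ of degree $4$. The cover $\wtilde{C} \to C'$ is given by a character $\chi$ of $\pi_1(C' \smallsetminus R)$ of order $6$, with the following properties:
\begin{equation}
\label{chi-conditions}
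\text{$\chi$ has local monodromy $-1$ at each point of $R$, and $\sigma^*\chi = \chi^{-1}$.}
\end{equation}
Let $U \subset V_{\bC}$ be the $\chi$-eigenspace. It has dimension $8 + 4 = 12$, and $V_{\bC} = U \oplus j^*U$, so $V$ has rank $6$ over $B$. The symmetric form $(u,u') = \int u \wedge j^*u'$ makes $U$ the standard representation of $\SO(V)_{\bC}$.
\end{construction}

We need to know the rational structure, the monodromy, and the number of moduli of~$V$. The first of these is the source of the nonsplit discriminant.

\begin{lemma}
\label{lemma-form}
The space $V$ is the orthogonal sum of a nonzero rational multiple of $\langle j,j \rangle$ and a hyperbolic space of rank $4$.
\end{lemma}

\begin{proof}
Identify homology with cohomology by Poincar\'e duality. Represent $a_1$ and $b_2$ by disjoint simple closed curves. Their lifts to $\wtilde{C}$ span an isotropic subspace; let $I \subset V$ be its $B$-part. Then $V$ is the orthogonal sum of $I^\perp/I$ and a hyperbolic space.

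The quotient $I^\perp/I$ is the $B$-part of the homology of the surface obtained by cutting $\wtilde{C}$ along these lifts and capping off. That surface is the $Q$-cover of a sphere with local monodromies $(j,j,j,j)$, so it is induced from a cyclic cover $F \colon y^4 = f(x)$ with $\deg f = 4$. Hence $I^\perp/I$ is similar to $H_F \otimes_{\bQ(j)} B$, where $H_F \subset \rH^1(F,\bQ)$ is the part on which $j^2 = -1$.

The hermitian space $H_F$ has rank $2$ over $\bQ(j) \cong \bQ(\sqrt{-1})$. It is definite, since its holomorphic forms $dx/y^3$ and $x\,dx/y^3$ lie in the same eigenspace. It contains a self-dual $\bZ[j,1/2]$-lattice, so its determinant is a power of $2$, which is a norm from $\bQ(j)$. Therefore $H_F \cong \pm\langle 1,1 \rangle$.
\end{proof}

The next argument follows the method of \cite{GLLM} for unramified covers.

\begin{lemma}
\label{lemma-monodromy}
The connected algebraic monodromy group and the generic Hodge group of $V$ over $T$ are both equal to $\SO(V)$.
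\end{lemma}

\begin{proof}
The first group is contained in the second \cite{andre}, which is contained in $\SO(V)$. So it suffices to treat monodromy.

Let $E$ be the $2$-dimensional complex representation of $B$, viewed as a local system on~$\Sigma$. Since $j$ fixes no nonzero vector, $U \cong \rH_1(\Sigma,E)$. The surface $\Sigma$ is obtained from a four-punctured torus $\Sigma_0$ by attaching a handle which carries $a_1$ and $b_1$, with meridian $a_1$. This gives
\[
U = (I_a \oplus I_b) \perp U_0, \qquad I_a = a_1 \otimes E, \quad I_b = b_1 \otimes E, \quad U_0 = \rH_1(\Sigma_0,E),
\]
where $I_a$ and $I_b$ are dual isotropic planes.

Let $\gamma \in \pi_1(\Sigma_0)$ satisfy $\rho(\gamma) = 1$, and drag one foot of the handle around $\gamma$. On the quotient $\pi_1(\Sigma_0) * \langle b_1 \rangle$ of $\pi_1(\Sigma)$ by $a_1$, the resulting diffeomorphism fixes $\pi_1(\Sigma_0)$ and multiplies $b_1$ by~$\gamma$. In particular it preserves $\rho$. On $U$ it fixes $I_a$, and modulo $I_a$ it fixes $U_0$ and sends $b_1 \otimes e$ to $b_1 \otimes e + \gamma \otimes e$. It therefore lies in the unipotent radical $N_a$ of the stabilizer of $I_a$, and its image in the abelianization $\Hom(E,U_0)$ of $N_a$ is $e \mapsto \gamma \otimes e$.

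These images span $\Hom(E,U_0)$. Indeed, $\pi_1(\Sigma_0)$ surjects onto $Q$, the loops $\gamma$ generate the homology of the corresponding cover of $\Sigma_0$, and $\Hom(E,U_0)$ is an isotypic quotient of that homology. A nonzero power of each transformation above lies in the monodromy group, whose Zariski closure thus contains $N_a$. By symmetry it contains the opposite unipotent radical $N_b$. These two groups generate $\SO(U)$.
\end{proof}

\begin{lemma}
\label{lemma-torelli}
The period map of $V$ on the universal cover of $T$ is an immersion.
\end{lemma}

\begin{proof}
The eigenspaces of $\rH^0(\wtilde{C},K_{\wtilde{C}})$ for $\chi^{\pm 1}$ are $\rH^0(C',L_\pm)$, where $L_\pm$ are line bundles of degree $10$ with $L_+ \otimes L_- = K_{C'}^2(R)$. The bundle $L_- \otimes L_+^{-1}$ is the flat bundle of one of the unramified characters $\chi^{\pm 2}$, so it is nontrivial of degree $0$. The image of the codifferential of the period map is the image of
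\[
\rH^0(L_+) \otimes \rH^0(L_-) \longrightarrow \rH^0(K_{C'}^2(R)) = \rH^0(K_{\wtilde{C}}^2)^{\mu_6} \longrightarrow \rH^0(K_{\wtilde{C}}^2)^Q,
\]
where the first map is multiplication and the second is averaging. The last space is the cotangent space of $T$.

By Green's $\rH^0$ lemma \cite[Theorem~4.e.1]{green}, the multiplication map is surjective whenever $L_+$ is base point free and $h^1(L_- \otimes L_+^{-1}) \leq h^0(L_+) - 2$. Here $\deg L_+ = 2g(C')$, and both sides of the inequality equal $4$.
\end{proof}

\section{A square root of the theta function}
\label{section-theta}

This section contains the geometric input for the proof. The important feature of the threefold below is that one of its eigenspaces contains just one holomorphic $3$-form.

\begin{proposition}
\label{proposition-threefold}
Let $\pi \colon C' \to C$ be a double cover of a genus $2$ curve branched at four points, with $C'$ not hyperelliptic. Let $\chi$ be a character of finite order satisfying~\eqref{chi-conditions}. Then there exist:
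\begin{enumerate}
\item A smooth projective threefold $X$, an action of a finite abelian group $G$ on $X$, and a character $\lambda$ of $G$ such that $\dim \rH^{3,0}(X)_\lambda = 1$.
\item A smooth projective curve $Z_1$ which is an abelian cover of $C'$, and a homomorphism $\kappa \colon \Gal(Z_1/C') \to G$ with $\lambda \circ \kappa = \chi$.
\item A smooth projective surface $Z_2$ and a dominant $\kappa$-equivariant rational map
\[
Z_1 \times Z_2 \dashrightarrow X.
\]
\end{enumerate}
\end{proposition}

\subsection{The theta divisor on the Prym variety}
Write $\pi_*\cO_{C'} = \cO_C \oplus \eta^{-1}$, so that $K_{C'} = \pi^*(K_C \otimes \eta)$. The anti-invariant $1$-forms on $C'$ are the sections of $K_C \otimes \eta$. Since $\pi$ is ramified, the kernel $P$ of $\Nm \colon J(C') \to J(C)$ is connected \cite{mumford}, and it has dimension $3$. After choosing an origin, we identify $P$ with its torsor
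\[
\{ L \in \Pic^4(C') \mid \Nm L \cong K_C \otimes \eta \}.
\]
Every such $L$ satisfies $L \otimes \sigma^*L \cong K_{C'}$.

Let $D \subset P$ be the scheme-theoretic intersection with the theta divisor $\Theta \subset \Pic^4(C')$. The effective divisors on $C'$ with norm in $|K_C \otimes \eta| \cong \bP^2$ form a finite cover of $\bP^2$. Hence $D$ is a divisor in $P$, and the open set $D^\circ \subset D$ on which $h^0(L) = 1$ is dense. For $L \in D^\circ$, let $E_L$ be the unique divisor in $|L|$.

\begin{lemma}
\label{lemma-singularities}
The divisor $D$ is smooth along $D^\circ$ and has multiplicity at most $2$ everywhere.
\end{lemma}

\begin{proof}
We use the Riemann--Kempf description of the tangent cones to $\Theta$ \cite[Chapter~VI]{ACGH}. Restricting a linear form to the tangent space of $P$ amounts to taking the anti-invariant part of a $1$-form on $C'$.

For a nonzero $s \in \rH^0(L)$, the divisor of the $1$-form $s \cdot \sigma^*s$ is pulled back from $|K_C \otimes \eta|$, so this form is anti-invariant. When $h^0(L) = 1$, it cuts out the tangent space of $\Theta$, and so $D$ is smooth at $L$.

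Otherwise $h^0(L) = 2$ by Clifford's theorem. For a basis $s_1,s_2$ of $\rH^0(L)$, the tangent cone to $\Theta$ is $\det(s_a \cdot \sigma^*s_b) = 0$. The restriction of this quadric to $P$ is $w_{11}w_{22} - w_{12}^2$, where
\[
w_{ab} = \tfrac12(s_a \cdot \sigma^*s_b + s_b \cdot \sigma^*s_a).
\]
If it vanished identically, the linear forms $w_{ab}$ would all be proportional. The quadratic map $s \mapsto s \cdot \sigma^*s$ would then have a nontrivial zero, which is absurd.
\end{proof}

Let $a \colon C' \to P$ be the Abel--Prym map $x \mapsto \cO(x - \sigma x)$.

\begin{lemma}
\label{lemma-square}
Let $\mu \colon C' \times D^\circ \to P$ be the map $(x,L) \mapsto L + a(x)$. Then
\[
\mu^*D = R \times D^\circ + 2\cE,
\]
where $\cE$ is the divisor with fiber $\sigma E_L$ over $L$.
\end{lemma}

\begin{proof}
Fix $L \in D^\circ$, and note that $|K_{C'} \otimes L^{-1}| = \{\sigma E_L\}$. For general $x$ we have $|L(x)| = \{x + E_L\}$, and by Riemann's theorem this divisor is the pullback of $\Theta$ along $y \mapsto L(x-y)$. By Serre duality, for general $y$ the pullback along $x \mapsto L(x-y)$ is $y + \sigma E_L$. Therefore the pullback of $\Theta$ to $C' \times C'$ is
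\[
\Delta + C' \times E_L + \sigma E_L \times C'.
\]
Its restriction to the graph $y = \sigma x$ is $R + 2\sigma E_L$. This proves the formula on every fiber over $D^\circ$, and the lemma follows.
\end{proof}

\subsection{Extracting the square root}
The line bundle $\cO(D)$ is not a square on $P$, so we first pass to an isogenous variety.

\begin{lemma}
\label{lemma-isogeny}
There is an isogeny $P_1 \to P$ of degree $2$ through which $1-\sigma \colon J(C') \to P$ factors, such that the preimage $D_1$ of $D$ satisfies $\cO(D_1) \cong M^2$ for a principal polarization~$M$. Moreover, the kernel of $1-\sigma$ on $\rH_1(C',\bZ)$ equals the image of $1+\sigma$.
\end{lemma}

\begin{proof}
As $\pi$ is ramified, $\pi_* \colon \rH_1(C',\bZ) \to \rH_1(C,\bZ)$ is surjective. Its transpose, the transfer, thus has primitive image $\Lambda^+$. It follows that $\Lambda^+$ is both the image of $1+\sigma$ and the lattice of invariants.

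The intersection form on $\Lambda^+$ has type $(2,2)$, so on its orthogonal complement $\Lambda = \rH_1(P,\bZ)$ it has type $(1,2,2)$. Let $\Lambda_0 \subset \Lambda$ consist of the vectors whose pairing with $\Lambda$ is even. This sublattice has index $4$. It contains the image of $1-\sigma$, because $\langle c - \sigma c, v \rangle = 2\langle c,v \rangle$ for $v \in \Lambda$. On a lattice $\Lambda_1$ strictly between $\Lambda_0$ and $\Lambda$ the form has type $(2,2,2)$. Take $P_1$ to be the abelian variety with homology $\Lambda_1$.
\end{proof}

Fix $r \in R$. Let $u \colon J(C') \to P_1$ be the lift of $1-\sigma$, and set $a_1(x) = u(\cO(x-r))$. Then $a_1$ lifts $a$, and $a_1 \circ \sigma = -a_1$. Let $D_1^\circ$ be a connected component of the preimage of $D^\circ$ in $P_1$. For $z \in D_1^\circ$ lying over $L$, let $M_z$ be the pullback of $M$ under translation by $z$, and put
\[
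\cN = a_1^*M_z \otimes \cO(-\sigma E_L).
\]
By Lemma~\ref{lemma-square} we have $\cN^2 \cong \cO(R)$. So $\cN$ defines a double cover of $C'$ branched along $R$, or equivalently a quadratic character $\alpha$ of $\pi_1(C' \smallsetminus R)$.

\begin{lemma}
\label{lemma-alpha}
We have $\sigma^*\alpha = \alpha$.
\end{lemma}

\begin{proof}
We must show that $\sigma^*\cN \cong \cN$. Recall that a line bundle on an abelian variety is totally symmetric if it is the square of a symmetric one. Such a bundle is determined by its first Chern class.

The bundle $\cL = M_z \otimes [-1]^*M_z$ is totally symmetric, and hence so is $u^*\cL$. If $\theta'$ and $\theta$ are the principal polarizations of $J(C')$ and $J(C)$, the class of $u^*\cL$ is
\[
(1-\sigma)^*\theta' = 4\theta' - (1+\sigma)^*\theta' = 4\theta' - \Nm^*(2\theta).
\]
For any curve $Z$ with base point $p$, the totally symmetric bundle of class twice the theta divisor pulls back to $K_Z(2p)$ under the Abel--Jacobi map. Therefore
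\[
a_1^*\cL \cong K_{C'}(2r)^{2} \otimes \pi^*\bigl(K_C(2\pi(r))\bigr)^{-1} \cong K_{C'}(R).
\]
Since $E_L + \sigma E_L$ is a canonical divisor, we find
\[
\cN \otimes \sigma^*\cN \cong a_1^*\cL \otimes K_{C'}^{-1} \cong \cO(R) \cong \cN^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition-threefold}]
By~\eqref{chi-conditions} and Lemma~\ref{lemma-alpha}, the character $\chi\alpha$ is unramified and is inverted by $\sigma$. By the last statement of Lemma~\ref{lemma-isogeny}, it factors through the image of $\rH_1(C',\bZ)$ in $\rH_1(P_1,\bZ)$. We may therefore write
\begin{equation}
\label{chi-factorization}
\chi = \alpha \cdot a_1^*\psi
\end{equation}
for a character $\psi$ of $\rH_1(P_1,\bZ)$ of finite order.

Let $X_0 \to P_1$ be the fiber product of the double cover defined by $M^2 \cong \cO(D_1)$ and the cyclic \'etale cover defined by $\psi$. Its Galois group is $G = \{\pm1\} \times \operatorname{im}\psi$. Let $\lambda$ be the product of the two tautological characters. By Lemma~\ref{lemma-singularities} and the splitting lemma, the singularities of $X_0$ have the analytic form $x_1x_2 = f(x_3,x_4)$ with $f \neq 0$. These are compound Du Val singularities, so they are canonical \cite{reid}. If $X \to X_0$ is a $G$-equivariant resolution, it follows that
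\[
\rH^{3,0}(X)_\lambda = \rH^0(X_0,K_{X_0})_\lambda = \rH^0(P_1, M \otimes \xi)
\]
for some $\xi \in \Pic^0(P_1)$. This space has dimension $1$, since $M$ is principal.

Now consider $\mu_1 \colon C' \times D_1^\circ \to P_1$, $(x,z) \mapsto z + a_1(x)$. It is dominant because $a_1(C')$ generates~$P_1$. By Lemma~\ref{lemma-square}, the normalized pullback of $X_0$ is an \'etale $G$-torsor over $(C' \smallsetminus R) \times D_1^\circ$. It is classified by a pair of homomorphisms
\[
\kappa \colon \pi_1(C' \smallsetminus R) \to G, \qquad \kappa' \colon \pi_1(D_1^\circ) \to G,
\]
and $\lambda \circ \kappa = \chi$ by~\eqref{chi-factorization}. Take for $Z_1$ and $Z_2$ smooth projective models of the covers defined by the kernels of $\kappa$ and $\kappa'$. Then $\mu_1$ lifts to the required rational map.
\end{proof}

\section{From spinors to Weil classes}
\label{section-spinors}

We return to the family over $T$ from Construction~\ref{construction-family}. The general $C'$ is not hyperelliptic: otherwise the hyperelliptic involution would descend to that of $C$ and preserve the four branch points. After replacing $T$ by a variety \'etale over it, we may therefore carry out the construction of Proposition~\ref{proposition-threefold} in a family, with $X$, $Z_1$, $Z_2$, and a resolution
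\[
Z_1 \times Z_2 \xleftarrow{\ b\ } Z \xrightarrow{\ g\ } X
\]
of the rational map all smooth and projective over $T$. With this choice of $T$, we prove the following.

\begin{theorem}
\label{theorem-cycles}
Let $t \in T$. Suppose that $V_t \cong \rH^1(A,\bQ)^{\oplus 2}$ as a Hodge structure, where $A$ is a Hodge generic abelian sixfold of Weil type. Then the Weil classes of $A$ are algebraic.
\end{theorem}

\subsection{The half-spin representation}
Identify $U$ with the $\chi$-eigenspace of $\rH^1(Z_1,\bC)$, and set
\[
W = \rH^2(Z_2,\bC), \qquad N = \rH^3(X,\bC)_\lambda.
\]
Since $\chi \neq 1$, the $\chi$-eigenspace of $\rH^3(Z_1 \times Z_2,\bC)$ is $U \otimes W$. Thus $b_*g^*$ maps $N$ to $U \otimes W$. Let $e_\lambda \in \bC[G]$ be the projector onto $N$, and define
\[
q = b_*g^* \circ e_\lambda \circ g_*b^* \in \End(U \otimes W).
\]
The endomorphism $q$ is flat over $T$. It is algebraic on every fiber, because the K\"unneth projectors of curves and surfaces are algebraic. The $(3,0)$-part of its image is the line $b_*g^*N^{3,0}$, on which $q$ is multiplication by $\deg g$.

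Let $\fg$ be the Lie algebra of the generic Hodge group of $\rH^1(Z_1) \oplus \rH^2(Z_2) \oplus \rH^3(X)$. It commutes with $q$. By Lemma~\ref{lemma-monodromy} we have a decomposition into ideals $\fg = \fs \oplus \fg'$, where $\fs \cong \mathfrak{so}(V)$ and $\fg'$ acts trivially on $V$. Write $\Xi = \Xi_{\fs} + \Xi'$ accordingly, at a very general point of $T$.

In the usual coordinates on a Cartan subalgebra of $\fs_{\bC} = \mathfrak{so}_{12}$, we have $\Xi_{\fs} = (1,\dots,1)$. For an irreducible representation $E$ of $\fs_{\bC}$, let $\ell(E)$ be the largest eigenvalue of $\Xi_{\fs}$. The smallest eigenvalue is $-\ell(E)$, since the Weyl group contains $-1$. The function $\ell$ is linear in the highest weight, and its values on the fundamental representations are
\[
\begin{array}{c|cccccc}
E & U & \bigwedge^2 U & \bigwedge^3 U & \bigwedge^4 U & S^- & S^+ \\ \hline
\ell(E) & 1 & 2 & 3 & 4 & 2 & 3
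\end{array}
\]
where $S^\pm$ are the half-spin representations. The top eigenspace of $E$ is the irreducible $\mathfrak{gl}_6$-module with the same highest weight. So it is a line if and only if the highest weight of $E$ is a multiple of that of $S^+$.

Recall that $U \otimes S^\mp = S^\pm \oplus E^\mp$, where $E^\mp$ is the Cartan product of $U$ and $S^\mp$. Let $\Pi$ be the projector of $U \otimes S^-$ onto $S^+$.

\begin{proposition}
\label{proposition-spinor}
Let $W_0 = S^- \otimes F$ be the $S^-$-isotypic part of $W$ for the action of $\fs_{\bC}$, with multiplicity space $F$. Then:
\begin{enumerate}
\item $\fg'$ acts trivially on $W_0$.
\item $q$ preserves $U \otimes W_0$ and acts on it as $\Pi \otimes \phi$, where $\phi \in \End(F)$ has a nonzero eigenvalue.
\end{enumerate}
\end{proposition}

\begin{proof}
Each irreducible constituent of $W$ has the form $E \boxtimes E'$, with $E$ and $E'$ irreducible for $\fs_{\bC}$ and $\fg'_{\bC}$. The eigenvalues of $\Xi$ on $W$ lie in $[-2,2]$. Hence $\ell(E) \leq 2$, and if equality holds then $\Xi'$ acts as zero on $E'$. The only representation with half-integral weights and $\ell \leq 2$ is $S^-$. So $W_0$ is the whole part of $W$ with half-integral weights, and in particular it is defined over $\bQ$. Since $\Xi'$ kills $W_0$, the minimality of $\fg$ implies that $\fg'$ does too. This proves~(1). It also shows that $U \otimes W_0$ is the part of $U \otimes W$ with half-integral weights, so $q$ preserves it.

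Let $E_1 \boxtimes E'$ be the irreducible subrepresentation of $\operatorname{im}q$ that contains the line of type $(3,0)$. Then $q$ acts on it as $\deg g$, and $E_1 \subset U \otimes E$ for a constituent $E \boxtimes E'$ of $W$. The top eigenspace of $E_1$ is a line and $\ell(E_1) \leq 3$, so $E_1$ is either trivial or $S^+$. If it were trivial, then $E = U$ and $\Xi'$ would have the eigenvalue $3$ on $E'$. This would give the eigenvalue $4$ for $\Xi$ on $W$, which is impossible. So $E_1 = S^+$, and our subrepresentation lies in
\[
U \otimes W_0 = (S^+ \oplus E^-) \otimes F.
\]

Finally, $\ell(E^-) = 3$ and the top eigenspace of $E^-$ is not a line. As $\operatorname{im}q$ has only one line of type $(3,0)$, the endomorphism $q$ kills $E^- \otimes F$. By Schur's lemma it acts on $U \otimes W_0$ as $\Pi \otimes \phi$, and $\deg g$ is an eigenvalue of $\phi$.
\end{proof}

\subsection{Construction of the cycles}

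\begin{proof}[Proof of Theorem~\ref{theorem-cycles}]
Transport the structures above to the fiber at $t$. The Lie algebra $\fg_t$ of the Hodge group at $t$ is contained in $\fg$. Its projection to $\fs$ is the Lie algebra of the Hodge group of $V_t$, which is $\mathfrak{su}(H)$ for $H = \rH^1(A,\bQ)$. Since $V_{t,\bC} \cong U^{\oplus 2}$, there is an equivariant isomorphism
\begin{equation}
\label{U-H}
U \cong H_{\bC} = H_+ \oplus H_-.
\end{equation}
It is induced by a $\bC$-linear combination of morphisms of Hodge structures $\rH^1(Z_1,\bQ) \to H$, so it is algebraic.

The summands $H_\pm$ are isotropic in $U$, because they are irreducible and not self-dual. We may thus take $\bigwedge^\bullet H_+$ as the spin module, with $H_+$ acting by exterior product and $H_-$ by contraction. Since $H_+$ has Hodge numbers $(3,3)$, the eigenvalue $3$ of $\Xi$ occurs in $\bigwedge^3 H_+$. Hence
\[
\textstyle S^- = \bigwedge^{\mathrm{even}} H_+.
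\]
The vector $1 \in \bigwedge^0 H_+$ and the projection $\tau \colon S^- \to \bigwedge^6 H_+ \cong \bC$ are invariant under $\SL(H_+)$.

Choose an eigenvector $v \in F$ of $\phi$ with nonzero eigenvalue, and $v^* \in F^\vee$ with $v^*(v) = 1$. By Proposition~\ref{proposition-spinor}(1), the vector $s = 1 \otimes v \in W$ and the functional $s^* = \tau \otimes v^* \in W^\vee$ are invariant under $\fg_t$. Here $s^*$ is extended by zero on the other isotypic parts. By Poincar\'e duality and the Lefschetz $(1,1)$ theorem on the surface $Z_2$, both $s$ and $s^*$ are algebraic.

For $i = 1,2,3$, let $q_i$ be the endomorphism of $U^{\otimes 3} \otimes W$ given by $q$ on the $i$-th copy of $U$ and on $W$. Contracting with $s$ and $s^*$ gives an algebraic tensor
\[
s^* \circ q_1q_2q_3 \circ s \in \End(U)^{\otimes 3}.
\]
The symmetric form on $U$ and its inverse are algebraic, so we may regard this tensor either as a $6$-linear form on $U$ or as an algebraic element of $U^{\otimes 6}$.

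Up to a nonzero constant, $\Pi$ is Clifford multiplication followed by its adjoint. Its matrix coefficient at $(u,u')$ is therefore a fixed nonzero multiple of the Clifford product $uu' \in \End(S^-)$. By Proposition~\ref{proposition-spinor}(2), our $6$-linear form is a nonzero multiple of
\[
(u_1,\dots,u_6) \longmapsto \tau(u_1u_2 \cdots u_6 \cdot 1) = \det(u_1^+, \dots, u_6^+),
\]
where $u_i^+$ is the component of $u_i$ in $H_+$. The corresponding element of $U^{\otimes 6}$ is a generator of $\bigwedge^6 H_-$.

Transporting it to $A^6$ by~\eqref{U-H} and restricting to the diagonal shows that the line $\bigwedge^6 H_- \subset \rH^6(A,\bC)$ is algebraic. So is its complex conjugate $\bigwedge^6 H_+$, and these two lines span the space of Weil classes.
\end{proof}

\section{Hodge generic curves}
\label{section-proof}

It remains to find points of $T$ to which Theorem~\ref{theorem-cycles} applies. We use special cases of two general results on Hodge loci. Recall that a \emph{special subvariety} of the base of a variation of Hodge structure is an irreducible component of the locus where the period point lies in the image of a Mumford--Tate subdomain. Such a subvariety $Y$ is algebraic, and we write $\cD_Y$ for its generic Mumford--Tate domain.

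\begin{theorem}
\label{theorem-hodge-loci}
Consider a polarizable integral variation of Hodge structure on a smooth connected quasi-projective variety $T$, with generic Mumford--Tate domain $\cD$. Assume that its period map is an immersion on the universal cover, and that its generic Hodge group is absolutely almost simple and equal to its connected algebraic monodromy group.
\begin{enumerate}
\item \textup{(Khelifa--Urbanik \cite{KU}; see also Eterovi\'c--Scanlon \cite{ES}.)} Let $\cD' \subsetneq \cD$ be a Mumford--Tate subdomain with $\dim T + \dim \cD' > \dim \cD$. Then the points whose period lies in a translate of $\cD'$ by a rational point of the generic Mumford--Tate group are dense in $T$.
\item \textup{(Baldi--Klingler--Ullmo \cite[Theorem~3.1]{BKU}.)} There is a dense Zariski open subset $T^\circ \subset T$ such that every special subvariety $Y$ of positive dimension meeting $T^\circ$ satisfies
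\[
\dim Y = \dim T + \dim \cD_Y - \dim \cD.
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem-main}]
Take $T$ as in \S\ref{section-spinors}. By Lemmas~\ref{lemma-monodromy} and~\ref{lemma-torelli}, the variation $V$ satisfies the hypotheses of Theorem~\ref{theorem-hodge-loci}, with $\cD = \cD_V$. By Lemmas~\ref{lemma-embedding} and~\ref{lemma-form}, we have $V \cong H \otimes_K B$ for a hermitian space $H$ of signature $(3,3)$ and discriminant $\delta_K$. The resulting subdomain $\cD_H \subset \cD_V$ satisfies
\[
\dim T + \dim \cD_H - \dim \cD_V = 7 + 9 - 15 = 1.
\]
By Theorem~\ref{theorem-hodge-loci}(1), some point of $T^\circ$ has its period in a rational translate of $\cD_H$. Translating $H$ only rescales its hermitian form, which preserves its signature and discriminant. So we may assume that the translate is $\cD_H$ itself.

Let $Y_0 \subset T$ be a special subvariety through this point defined by $\cD_H$. Locally $\cD_H$ is cut out by six equations, so $\dim Y_0 \geq 1$. Theorem~\ref{theorem-hodge-loci}(2) gives $\dim Y_0 = \dim \cD_{Y_0} - 8$. Since $\cD_{Y_0} \subset \cD_H$, it follows that $Y_0$ is a curve and $\cD_{Y_0} = \cD_H$.

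The Lie algebra of the generic Hodge group on $Y_0$ thus contains the noncompact part of $\mathfrak{su}(3,3)$, which generates the whole algebra. So for very general $t \in Y_0$ we have $V_t \cong \rH^1(A,\bQ)^{\oplus 2}$, with $A$ a Hodge generic sixfold of Weil type for $K$ of discriminant $\delta_K$. By Theorem~\ref{theorem-cycles}, the Weil classes of $A$ are algebraic.

For suitable arithmetic groups, the map $\Gamma_H \backslash \cD_H \to \Gamma_V \backslash \cD_V$ is a finite morphism whose image contains the period image of $Y_0$. That period image is a curve by Lemma~\ref{lemma-torelli}. Lifting its closure gives a Hodge generic irreducible algebraic curve $Y \subset \Gamma_H \backslash \cD_H$ whose very general member has algebraic Weil classes. The locus where the Weil classes are algebraic is a countable union of closed subvarieties, so it contains all of $Y$. Only countably many points of $Y$ fail to be Hodge generic, and Lemma~\ref{lemma-powers} applies at all the others.

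Finally, $\mathcal{M}$ is also an arithmetic quotient of $\cD_H$. The translates of $Y$ under $\SU(H)(\bQ)$ give countably many algebraic curves in $\mathcal{M}$. They have the same properties as $Y$, since they parameterize $K$-isogenous sixfolds. Their union is dense, because $\SU(H)(\bQ)$ is dense in $\SU(3,3)$, which acts transitively on $\cD_H$.
\end{proof}

\begin{remark}
Both limitations of Theorem~\ref{theorem-main} come from the family $T$. We obtain only curves because the period image of $T$ has codimension $8$ in $\cD_V$, and we obtain the single discriminant $\delta_K$ because of Lemma~\ref{lemma-form}. The argument of \S\ref{section-spinors} applies to any family with generic Hodge group $\SO(V)$ that admits a surface and a threefold as in Proposition~\ref{proposition-threefold}. If such a family dominated the moduli space of twelvefolds for the form $V$ of Lemma~\ref{lemma-form}, the Weil classes would be algebraic on all of $\mathcal{M}$. We do not know whether one exists.
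\end{remark}

\end{document}
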